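\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kD}{\mathcal{D}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kG}{\mathcal{G}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\kT}{\mathcal{T}}
\newcommand{\wt}{\widetilde}

\title[Random walk on a conservative particle system]
{Random walk on a conservative particle system:\\
a power-law bound at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper bounds the fluctuations of a green particle that jumps between
neighbouring sites of $\Z$ at rates determined by a field of red particles.
The red particles are in equilibrium at density $\mu$, and form a system of
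independent random walks, a symmetric zero-range process, or a simple exclusion
process (symmetric or asymmetric). It is shown that, for every $\mu$, the green
particle has a speed $v(\mu)$ and stays within distance $t^{1-\delta}$ of the
corresponding line up to time $t$, outside an event of stretched exponentially
small probability, and that $v$ is H\"older continuous. The exponent $\delta>0$
is an absolute constant. No monotonicity, ellipticity or ballisticity is assumed.
The difficult case is the critical one, in which the green particle travels with
the density fluctuations of the red field and never leaves them behind. The proof
shows that a walk which is nearly ballistic on one large scale is ballistic with
overwhelming probability. It combines a planar crossing argument with the
spectral gap of the red dynamics.
\end{abstract}

\maketitle

\section{Introduction and background}
\label{S1}

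\subsection{Model and main theorem}

A \emph{green} particle moves on $\Z$ through a field of \emph{red} particles,
which influence it but are not influenced by it. Let $N(x,t)$ be the number of
red particles at $x$ at time $t$. Fix $a^+,a^-\geq0$ with $a^++a^->0$. A red
particle moves from $x$ to $x\pm1$ at rate $a^\pm\,b(N(x,t),N(x\pm1,t))$, and we
treat three choices of $b$.
\begin{itemize}
\item[(I)] \emph{Independent random walks}: $b(k,l)=g(k)=k$, with arbitrary $a^\pm$.
\item[(Z)] \emph{Symmetric zero-range process}: $b(k,l)=g(k)$ and $a^+=a^-$, where
$g(0)=0$ and the increments $g(k+1)-g(k)$ are positive and bounded away from $0$
and $\infty$.
\item[(E)] \emph{Simple exclusion process}: $b(k,l)=k(1-l)$ for $k,l\in\{0,1\}$,
with arbitrary $a^\pm$.
\end{itemize}
The initial state has the invariant product law $\nu_\mu$ with mean $\mu$. In
cases (I) and (Z), $\mu\in(0,\infty)$ and the marginal is proportional to
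$z^k/[g(1)\cdots g(k)]$ for a suitable $z$. In case (E), $\mu\in(0,1)$ and the
marginal is Bernoulli. Fluctuations of the density travel at the
\emph{characteristic speed}
\begin{equation}
\chi=\chi(\mu)=
\begin{cases}
a^+-a^- &\text{in cases (I) and (Z)},\\
(a^+-a^-)(1-2\mu) &\text{in case (E)}.
\end{cases}
\end{equation}

Let $p^+,p^-\geq0$ be arbitrary functions of $(\eta(x))_{|x|\leq R}$, for some
$R<\infty$, with $p^++p^-\leq1$. The green particle starts at $\kG(0)=0$ and, at
time $t$, jumps from $x$ to $x\pm1$ at rate $p^\pm(N(x+\cdot,t))$. The joint law
of $N$ and $\kG$ is denoted by $P^\mu$.

\begin{theo}
\label{thm1}
There is an absolute constant $\delta>0$ with the following property. In each of
the cases {\rm (I)}, {\rm (Z)}, {\rm (E)}, and for all $p^\pm$, there is a function
$\mu\mapsto v(\mu)$ such that, for every compact set $\kK$ of densities and some
$C<\infty$:\\
{\rm (a)} For all $\mu\in\kK$ and $t\geq1$,
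\begin{equation}
\label{main}
P^\mu\Big\{\sup_{0\leq s\leq t}|\kG(s)-v(\mu)s|>t^{1-\delta}\Big\}
\leq C\exp(-t^\delta).
\end{equation}
{\rm (b)} For all $\mu,\mu'\in\kK$, $|v(\mu)-v(\mu')|\leq C|\mu-\mu'|^\delta$.
\end{theo}

\noindent
In particular, $\kG(t)/t\to v(\mu)$ $P^\mu$-a.s., with no exceptional density.

\subsection{Discussion}

When $v(\mu)\neq\chi(\mu)$, the green particle keeps entering parts of the red
field that are nearly independent of what it has met before. Call $\mu_c$
\emph{critical} when $v(\mu_c)=\chi(\mu_c)$. By Theorem~\ref{thm1}(b), a critical
density exists whenever $v-\chi$ changes sign. An example is $\mu_c=\frac12$ for
symmetric exclusion with
\begin{equation}
p^+(\eta)=1-p^-(\eta)=p\,\eta(0)+(1-p)(1-\eta(0)),\qquad p\in(\tfrac12,1].
\end{equation}
At a critical density the green particle meets the same long-lived fluctuations
over and over, and no renewal structure is available. This is the main case of
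the theorem, which gives
\begin{equation}
\label{crit}
\kG(t)-\chi(\mu_c)t=O(t^{1-\delta})\quad P^{\mu_c}\text{-a.s.},\qquad
|v(\mu)-\chi(\mu)|\leq C|\mu-\mu_c|^\delta.
\end{equation}
The motion of the red particles is essential here. In a static i.i.d.\ environment
a walk can have speed zero and yet be of order $t/\log t$ \cite{KKS}.

For the proof we move along with the characteristic and start a walker from every
space-time point. Let $u(t)$ and $w(t)$ be, roughly, the mean distances that
these walkers gain to the right and to the left of a given site in time $t$.
Information spreads sideways slowly in the red field, which makes $u$ subadditive.
So if $u(L)\geq L^{1-\delta_0}$, then $u$ is almost linear on some smaller scale.
On that scale the walkers move almost along straight lines and, since they cannot
cross each other, $w$ is much smaller than $u$. This imbalance reproduces itself
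on all larger scales up to $L$.

It remains to rule out \emph{traps}. A strip that is wide enough to be useful
relaxes too slowly for a direct argument. We therefore cut it into narrow strips,
let all of these relax simultaneously, and cross them along a staircase. The
green particle then advances steadily, and its displacement is a sum of nearly
independent pieces. If, on the other hand, $u(L)$ and $w(L)$ are both below
$L^{1-\delta_0}$, then the displacement is small to begin with.

\subsection{Literature}

Den Hollander, Kesten and Sidoravicius \cite{dHKS} considered independent
symmetric walks on $\Z^d$ and identified the empirical speed in the limit
$\mu\to\infty$. They asked for a law of large numbers at fixed $\mu$, and for
extensions to the exclusion process and the zero-range process. For
nearest-neighbour jumps on $\Z$, Theorem~\ref{thm1} answers both questions, with
a rate.

Laws of large numbers and central limit theorems were subsequently obtained in
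perturbative regimes (see e.g.\ \cite{HHSST}, \cite{BHSST}, \cite{HS}), and at all
densities in high dimensions \cite{BV}. The closest results are one-dimensional.
For symmetric exclusion and independent symmetric walks, with jump probabilities
that are monotone in the occupation number, Hil\'ario, Kious and Teixeira
\cite{HKT} proved a law of large numbers at all but two densities, and a central
limit theorem when the speed is non-zero. Conchon-Kerjan, Kious and Rodriguez
\cite{CKR} reduced the exceptional set to one critical density. Among their open
questions are whether the speed is continuous or H\"older continuous there, and
whether any bound on the critical fluctuations can be proved. Conchon-Kerjan and
Palaniappan \cite{CP} extended the law of large numbers to independent walks with
drift, again apart from one density, and name asymmetric exclusion as an open
case. For asymmetric exclusion and for the zero-range process, Arcanjo, Baldasso,
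Hil\'ario and dos Santos \cite{ABHS} proved a law of large numbers under a
ballisticity assumption. An upper bound of the form $t^{1-\delta}$ is also posed
as a problem in \cite{BHKT}, for a different class of environments. In
\cite{HKT}, \cite{CKR} and \cite{CP} the green particle jumps at integer times.
We work in continuous time, as in \cite{dHKS}.

Several ingredients of the proof are borrowed. Coalescing walkers and lateral
decoupling come from \cite{BHT} and \cite{HKT}, and approximation by a field with
finite range of dependence is used in \cite{BHKT}. Obtaining a power law from a
constant loss on each scale is familiar from percolation, see \cite{AB} and
especially the bound on the width of critical oriented clusters in \cite{DTT}.
Lemma~\ref{lemav} is a quantitative form of the one-block estimate of \cite{GPV}.
For asymmetric exclusion we rely on the tail bound for the second class particle
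due to Landon and Sosoe \cite{LS}. Unlike \cite{HKT}, \cite{CKR} and \cite{CP},
we do not decouple by raising the density, which is why $p^\pm$ need not be
monotone.

\subsection{Open problems and outline}

The constant $\delta$ produced by the proof is very small, and \eqref{crit} falls
well short of the expected exponents. For symmetric environments, Huveneers
\cite{Hu} predicts that the critical fluctuations are of order $t^{1/2}$ and that
the speed vanishes quadratically in the bias, both up to possible logarithmic
corrections. We have not been able to prove this. Our argument uses planarity in
an essential way, so it does not cover longer jumps or $d\geq2$. For the
asymmetric zero-range process we lack the estimate \eqref{SC}.

Section~\ref{S2} sets up the crossing variables and collects their basic
properties. Section~\ref{S3} contains two propositions, which show that a nearly
ballistic walk neither backtracks nor gets trapped. Theorem~\ref{thm1} is deduced
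from them in Section~\ref{S4}. Appendix~\ref{appA} proves the lateral independence
of the red field.

\section{Preparations}
\label{S2}

Fix the red dynamics, $p^\pm$ and $\kK$. Let $\mu\in\kK$, and write $P,E,\nu$ for
$P^\mu,E^\mu,\nu_\mu$. Constants $c,C>0$, and thresholds implicit in the word
``large'', may depend on the fixed data but not on $\mu$. A quantity indexed by a
scale $T$ is \emph{negligible} if it is at most $C\exp(-T^\alpha)$ with $\alpha>0$
absolute, and an event is negligible if its probability is. The scales within one
argument always lie between fixed powers of each other, so it does not matter
which of them is called $T$. A union of polynomially many negligible events is
negligible. The class of models is closed under $x\mapsto-x$, so every statement
has a \emph{mirror image}. The preparations are divided into six parts.

\medskip\noindent
{\bf 1.} Give each $x\in\Z$ a Poisson clock of rate 1 with uniform marks in
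$[0,1]$, independently of $N$. If the clock at $x$ rings at time $t$ with mark
$U$, draw an arrow to $x+1$ when $U<p^+(N(x+\cdot,t))$, and an arrow to $x-1$ when
$U>1-p^-(N(x+\cdot,t))$. Following the arrows from $(0,0)$ produces $\kG$. We
follow them from every space-time point and view the result in a moving frame.
Let $\zeta(t)$ be $\chi t$ rounded towards zero. From now on, position
$x+\zeta(t)$ at time $t$ is called \emph{site} $x$. A \emph{path} is one of the
above trajectories, expressed in terms of sites, and $X=\kG-\zeta$ is the path
from $(0,0)$.

Paths are right-continuous and make steps of size 1. A jump of $\zeta$ moves all
paths together, and a.s.\ every other jump concerns the paths at one site only.
Hence paths stay \emph{ordered}: if $Y(s)\leq Y'(s)$, then $Y\leq Y'$ from time
$s$ onwards.

\medskip\noindent
{\bf 2.} For a site $x$ and a compact time interval $J$, the \emph{reach}
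$M^\pm(x,J)$ is the largest $m\in\N_0$ such that some path is at $x$ at a time in
$J$, and at $x\pm m$ at the same or a later time in $J$. Put
$M^\pm(t)=M^\pm(0,[0,t])$. The following hold.
\begin{itemize}
\item[(R1)] A path that is $\leq x$ at some time in $J$ stays $\leq x+M^+(x,J)$
for the rest of $J$.
\item[(R2)] A path that stays $\geq x$ throughout $J$ is $\geq x+M^+(x,J)$ at some
time in $J$.
\item[(R3)] The event $\{M^+(x,J)\geq m\}$ is determined by the arrows at the
sites $x,\dots,x+m-1$ during $J$.
\item[(R4)] In the stochastic order, $M^+(x,J)$ lies between $M^+(|J|)-2$ and
$M^+(|J|)+2$, and $M^+(t)$ is at most $|\chi|t$ plus a Poisson variable with
mean $t$.
\end{itemize}
Indeed, (R1) holds because steps have size 1, and (R2) because paths stay ordered.
For (R3), start the path at its last visit to $x$ before it hits $x+m$. The first
part of (R4) follows from stationarity and
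\begin{equation}
\label{frames}
|\zeta(s+t)-\zeta(s)-\zeta(t)|\leq1.
\end{equation}
The second part holds because crossing a given interval of $\Z$ requires
successive rings at its successive points. By (R4), a negligible event contributes
$o(1)$ to the first two moments of a reach.

\medskip\noindent
{\bf 3.} The \emph{inputs} at site $x$ are $N(x,0)$ and the rings at site $x$ of
all clocks, both those of Part 1 and those that drive the red particles (see
Appendix~\ref{appA}). Inputs at different sites are i.i.d. Put
\begin{equation}
\sigma(T)=\lceil 2T^{0.67}\rceil.
\end{equation}
The next proposition is proved in Appendix~\ref{appA}.

\begin{prop}
\label{proploc}
For large $T$ there is a field of \emph{modified arrows} on $\Z\times[0,T]$, with
a law that is invariant under spatial translations, such that:\\
{\rm (a)} At any given site, modified and true arrows coincide outside a
negligible event.\\
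{\rm (b)} The modified arrows at site $x$ are a function of the inputs at distance
less than $T^{0.67}$ from $x$ and of an auxiliary variable attached to $x$. The
auxiliary variables are independent of each other and of the inputs.
\end{prop}

\noindent
Thus modified arrows in sets of sites at mutual distances at least $\sigma(T)$
are independent.

\medskip\noindent
{\bf 4.} Given intervals $J_1,\dots,J_n\subset[0,T]$ with $n\leq T$, and a site
$x_1$, define a \emph{chain} by
\begin{equation}
\label{chain}
M_i=M^+(x_i,J_i),\qquad x_{i+1}=x_i+M_i+\sigma(T).
\end{equation}
If the $J_i$ are consecutive, then repeated use of (R1) gives
\begin{equation}
\label{subadd}
M^+(x_1,J_1\cup\dots\cup J_n)\leq\sum_{i=1}^n\,[M_i+\sigma(T)].
\end{equation}

\begin{lem}
\label{lemchain}
There is a coupling under which, outside a negligible event, $M_1,\dots,M_n$
coincide with independent variables distributed as $M^+(0,J_1),\dots,M^+(0,J_n)$.
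\end{lem}

\begin{proof}
Run the recursion \eqref{chain} with the modified arrows, to get $\wt M_i$. By
(R3), the event $\{\wt M_1=m_1,\dots,\wt M_i=m_i\}$ depends on the sites up to
$x_i+m_i$, and on this event $\wt M_{i+1}$ depends on the sites from
$x_i+m_i+\sigma(T)$ onwards. So the $\wt M_i$ are independent, and $\wt M_i$ is
distributed as the modified version of $M^+(0,J_i)$. Outside a negligible event,
true and modified arrows agree at all sites $x$ within distance $T^3$ of $x_1$,
and $M^+(x,[0,T])\leq CT$ at all these sites. Then $\wt M_i=M_i$ for all $i$. For
the same reason, the laws of $\wt M_i$ and $M^+(0,J_i)$ are at negligible distance
in total variation.
\end{proof}

\noindent
{\bf 5.} Define
\begin{equation}
u(t)=E\{M^+(t)\}+t^{0.675},\qquad w(t)=E\{M^-(t)\}+t^{0.675}.
\end{equation}
These functions are increasing, and are at most $Ct$ for $t\geq1$. Note that
$\sigma(Kt)=o(t^{0.675})$ for fixed $K$.

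\begin{lem}
\label{lemu}
Let $t$ be large, and let $M=M^+(x,J)$ with $|J|=t$.\\
{\rm (a)} $P\{M\geq4ku(t)\}\leq2^{-k}+\varepsilon(t)$ for all $k\in\N$, with
$\varepsilon(t)$ negligible, and $E\{M^2\}\leq200\,u(t)^2$.\\
{\rm (b)} $P\{M<r\}\leq3r/u(t)$ for all $r\geq t^{0.675}$.\\
{\rm (c)} $u(2t)\leq2u(t)$. Consequently, $u(t')/t'\leq2u(t)/t$ for all $t'\geq t$.
\end{lem}

\begin{proof}
Write $\sigma=\sigma(t)$. Uniformly in $k,m\in\N$,
\begin{equation}
\label{series}
P\{M^+(t)\geq k(m+\sigma)\}\leq P\{M^+(t)\geq m\}^k+\varepsilon(t).
\end{equation}
If $k(m+\sigma)>Ct$, this follows from (R4). Otherwise, note that the event on the
left implies $M^+(j(m+\sigma),[0,t])\geq m$ for $0\leq j<k$, and use (R3) and
Proposition~\ref{proploc}.

(a) Take $m=\lfloor2E\{M^+(t)\}\rfloor+1$. Then $P\{M^+(t)\geq m\}\leq\frac12$ and
$m+\sigma+2\leq4u(t)$, so the tail bound follows from \eqref{series} and (R4). It
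gives $E\{M^2\}\leq16u(t)^2\sum_{k\geq0}(k+1)^22^{-k}+o(1)=192\,u(t)^2+o(1)$.

(b) Take $m=\lceil r\rceil+2$ and $\tau=P\{M^+(t)<m\}\geq P\{M<r\}$. Summing
\eqref{series} over $k\leq Ct/(m+\sigma)$, and using (R4) for the remaining terms,
we get $E\{M^+(t)\}\leq(m+\sigma)/\tau+1$. Hence
$\tau u(t)\leq m+\sigma+1+t^{0.675}\leq3r$.

(c) By \eqref{subadd}, Lemma~\ref{lemchain} and (R4),
$E\{M^+(2t)\}\leq2E\{M^+(t)\}+2\sigma(2t)+5$. Now use $2^{0.675}<2$.
\end{proof}

\noindent
{\bf 6.} The only estimate on mixing in time that we need is the following.

\begin{lem}
\label{lemav}
Let $r,\ell,m\in\N$, with $r$ large and $\ell\geq10r$. Let $\psi$ be a
$[0,1]$-valued function of $(\eta(x))_{|x|\leq4r}$, let $G$ be the set of $\eta$
whose average over $[-\ell,\ell]$ is within $r^{-1/2}$ of $\mu$, and let
$V=\psi1_G$. Then $\nu(G^c)\leq2e^{-c\ell/r}$ and, with $\theta=cr/\ell^3$, for all
$T>0$,
\begin{equation}
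\label{expav}
E\exp\Big[\theta\int_0^T\sum_{j=0}^{m-1}V\big(N(jr+\zeta(s)+\cdot,s)\big)\,ds\Big]
\leq\exp\big[C\theta mT\,\nu(\psi)^{0.9}\big].
\end{equation}
\end{lem}

\begin{proof}
The bound on $\nu(G^c)$ is Chernoff's. Let $S$ be the number of particles in
$\Delta=[-\ell,\ell]$. We first show that
\begin{equation}
\label{ens}
\nu(V\mid S)\leq\beta:=C\nu(\psi)^{0.9}.
\end{equation}
Fix a value $n$ of $S$ such that $\mu'=n/(2\ell+1)$ is within $r^{-1/2}$ of $\mu$.
The conditional law given $S=n$ is the same under $\nu_\mu$ and $\nu_{\mu'}$. Its
marginal on $[-4r,4r]$ has, with respect to $\nu_{\mu'}$, a density at most
$\sup_k\nu_{\mu'}(S'=k)/\nu_{\mu'}(S=n)$, where $S'$ counts the particles in
$\Delta\setminus[-4r,4r]$. This ratio is at most $C$ by the local limit theorem,
which is uniform on compact sets of densities. The density of $\nu_{\mu'}$ with
respect to $\nu_\mu$ on $[-4r,4r]$ has tenth moment
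$[1+O(|\mu'-\mu|^2)]^{8r+1}\leq C$. H\"older's inequality now gives \eqref{ens}.

It suffices to prove \eqref{expav} for the same dynamics on a large discrete
circle, whose length we afterwards send to infinity. There $\nu$ is invariant, and
the state space splits into finite classes according to the number of particles.
Let $\kD(f)=-\nu(f\mathcal{L}f)$, with $\mathcal{L}$ the generator. This is the
Dirichlet form of the symmetric system in which both $a^\pm$ are replaced by
$\frac12(a^++a^-)$. For bounded potentials $W_s$ that are piecewise constant in
$s$, the Feynman--Kac bound states that
\begin{equation}
\label{FK}
\log E\exp\int_0^TW_s(N(s))\,ds\leq
\int_0^T\sup_{\nu(f^2)=1}\big\{\nu(W_sf^2)-\kD(f)\big\}\,ds.
\end{equation}
(Differentiate the squared $L^2(\nu)$-norm of the Feynman--Kac evolution, as in
\cite[Appendix 1, Section 7]{KL}. Reversibility is not needed.)

Let $V_j,\Delta_j$ be the translates of $V,\Delta$ by $jr+\zeta(s)$. Let $f_j$ be
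the conditional expectation of $f$ given the number of particles in $\Delta_j$ and
the configuration outside $\Delta_j$. The symmetric system on an interval of
length $2\ell+1$ has spectral gap at least $c\ell^{-2}$, whatever the number of
particles: see \cite{LSV} for (I) and (Z), and \cite{Qu} for (E). So
$\nu((f-f_j)^2)\leq C\ell^2\kD_j(f)$, where $\kD_j$ is the part of $\kD$ coming
from the edges in $\Delta_j$. By \eqref{ens}, if $\nu(f^2)=1$, then
\[
\nu(V_jf^2)\leq2\nu(V_jf_j^2)+2\nu((f-f_j)^2)\leq2\beta+C\ell^2\kD_j(f).
\]
Each edge lies in at most $3\ell/r$ of the $\Delta_j$. Hence
$\theta\sum_j\nu(V_jf^2)-\kD(f)\leq2\theta m\beta$ when the constant in $\theta$ is
small enough, and \eqref{FK} gives \eqref{expav}.
\end{proof}

\section{Two propositions}
\label{S3}

Both propositions in this section assume that $u(L)\geq L^{1-\delta_0}$. The first
says that paths then gain very little ground to the left. It rests on two
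auxiliary lemmas, of which one creates an imbalance between $u$ and $w$ and the
other preserves it. The second proposition says that the reach to the right is
large with overwhelming probability.

\subsection{First auxiliary lemma}

\begin{lem}
\label{lemrigid}
Let $K\geq2$ be an integer. For every integer $n$ above a threshold that depends
only on $K$ there is a $\kappa=\kappa(K,n)\in(0,\frac12]$ such that, with $Q=2Kn$,
for large $t$,
\begin{equation}
u(Qt)\geq(1-\kappa)\,Q\,u(t)\quad\Longrightarrow\quad
w(Qt)\leq\frac{48}{K}\,u(Qt).
\end{equation}
\end{lem}

\begin{proof}
Put $h=nt$ and $U=nu(t)$, and for integers $0\leq i<j\leq3K$ write
$M_{i,j}=M^+(0,[ih,jh])$. Consider the events
\begin{align*}
A_1&=\{M_{i,j}\leq(j-i+\tfrac14)U\text{ for all }0\leq i<j\leq3K\},\\
A_2&=\{M_{i,i+2K}\geq(2K-\tfrac12)U\text{ for all }0\leq i\leq K\}.
\end{align*}
The first imposes a speed limit. The second says that this limit is almost
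attained.

Cut $[ih,jh]$ into intervals of length $t$, and apply \eqref{subadd} and
Lemma~\ref{lemchain} with $T=3Kh$. Outside a negligible event, $M_{i,j}$ is at most
a sum of $(j-i)n$ independent variables. Each has mean at most
$E\{M^+(t)\}+2+\sigma(T)\leq u(t)$ and, by Lemma~\ref{lemu}(a), variance at most
$200\,u(t)^2$. Therefore
\begin{equation}
\label{pospart}
E\{(M_{i,j}-(j-i)U)_+\}\leq25\sqrt{K/n}\;U.
\end{equation}
By (R4) and the hypothesis,
\[
E\{M_{i,i+2K}\}\geq u(Qt)-(Qt)^{0.675}-2\geq2KU-(2K\kappa+2Q^{0.675}/n)\,U.
\]
Together with \eqref{pospart}, this gives
\begin{equation}
\label{negpart}
E\{(2KU-M_{i,i+2K})_+\}\leq\big(25\sqrt{K/n}+2K\kappa+2Q^{0.675}/n\big)\,U.
\end{equation}
If $n$ is big enough and $\kappa$ is small enough, then
(\ref{pospart}--\ref{negpart}) and Markov's inequality yield
$P\{A_1\cap A_2\}\geq\frac12$.

Let $r=\lceil3U\rceil$. We claim that
\begin{equation}
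\label{noleft}
M^-(r,[h,(K+1)h])<r\qquad\text{on }A_1\cap A_2.
\end{equation}
Suppose not. Then a path $Y$ is at $r$ at a time $s_1$ and first hits $0$
afterwards at a time $s_2$, where $h\leq s_1<s_2\leq(K+1)h$. Choose
$0\leq i\leq K-1$ with $(i+1)h\leq s_1<(i+2)h$. Let $Y'$ be a path that realizes
$M_{i,i+2K}$, being at $0$ at time $s'$ and at $M_{i,i+2K}$ at time $s''$.

If $s''\leq s_2$, then $M_{i,i+2K}\leq M_{i,K+1}\leq(K+\frac54)U$, which
contradicts $A_2$. So $s''>s_2$. We check that $Y'$ is $\leq0$ at some time in
$[s_2,s'']$. This is clear if $s'\geq s_2$. If $s_1<s'<s_2$, then
$Y'(s')=0\leq Y(s')$. If $s'\leq s_1$, then
$Y'(s_1)\leq M_{i,i+2}\leq\frac94U<Y(s_1)$. In the last two cases the ordering of
paths gives $Y'(s_2)\leq Y(s_2)=0$. Since $s_2\geq(i+1)h$, (R1) now shows that
\[
M_{i,i+2K}\leq M_{i+1,i+2K}\leq(2K-\tfrac34)U.
\]
This again contradicts $A_2$, and \eqref{noleft} follows.

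We may assume that $n\geq K^3$, so that $r\geq(Kh)^{0.675}$. By \eqref{noleft} and
the mirror image of Lemma~\ref{lemu}(b), $w(Kh)\leq6r\leq24U$. Hence
$w(Qt)\leq2w(Kh)\leq48U$, whereas $u(Qt)\geq KU$.
\end{proof}

\subsection{Second auxiliary lemma}

\begin{lem}
\label{lemcontr}
There is an absolute constant $q$, which is a power of $2$, such that for large
$t$,
\begin{equation}
u(t)\geq q^2w(t)\quad\Longrightarrow\quad w(qt)\leq q^{0.68}\,w(t).
\end{equation}
\end{lem}

\begin{proof}
Let $r=\lceil q^{0.675}w(t)\rceil$, so that $r\geq(qt)^{0.675}$. Suppose that
$M^-(r,[0,qt])\geq r$. Then some path leaves $r$ at a time $s_1>0$, and stays in
$[0,r-1]$ until it hits $0$ at a time $s_2\leq qt$. If $[s_1,s_2]$ contains one of
the intervals $[it,(i+1)t]$, $0\leq i<q$, then (R2) shows that
$M^+(0,[it,(i+1)t])<r$. If it contains none of them, then
$M^-(r,[it,(i+2)t])\geq r$ for the largest $i$ with $it<s_1$.

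We bound the first possibility with Lemma~\ref{lemu}(b), and the second with the
mirror image of Lemma~\ref{lemu}(a). Since $w(2t)\leq2w(t)$, we obtain
\begin{align*}
P\{M^-(r,[0,qt])\geq r\}
&\leq\frac{3qr}{u(t)}+q\,2^{-\lfloor q^{0.675}/8\rfloor}+o(1)\\
&\leq6q^{-0.325}+q\,2^{-\lfloor q^{0.675}/8\rfloor}+o(1).
\end{align*}
For $q$ big enough this is at most $\frac12$. The mirror image of
Lemma~\ref{lemu}(b) then gives $w(qt)\leq6r\leq12q^{0.675}w(t)$, and it suffices
to require also that $q^{0.005}\geq12$.
\end{proof}

\subsection{First proposition}

\begin{prop}
\label{prop1}
There is an absolute constant $\delta_0\in(0,10^{-4}]$ such that, if $L$ is large
and $u(L)\geq L^{1-\delta_0}$, then
\begin{equation}
\label{wbound}
w(t)\leq L^{0.001}\,t^{0.68},\qquad L^{0.003}\leq t\leq L.
\end{equation}
\end{prop}

\begin{proof}
Take $q$ from Lemma~\ref{lemcontr} and $K=128q^2$. In Lemma~\ref{lemrigid} choose
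$n$ such that $Q$ is a power of $q$. Choose $\gamma\in(0,0.1]$ with
$Q^{-\gamma}\geq1-\kappa$, and put $\delta_0=0.001\gamma$. All these constants are
absolute.

Let $\kT$ be the set of scales $Lq^{-j}$, $j\in\N_0$, that are at least
$L^{0.001}$, and let $t_0$ minimize $t^{\gamma-1}u(t)$ over $\kT$. By repeated
halving, Lemma~\ref{lemu}(c) gives $u(t_0)/t_0\geq u(L)/L\geq L^{-\delta_0}$.
Comparison with the smallest element of $\kT$ yields
$t_0^\gamma L^{-\delta_0}\leq C(qL^{0.001})^\gamma$, and so $t_0\leq CL^{0.002}$.
Thus $t_1=Qt_0$ belongs to $\kT$, and $t_1\leq L^{0.003}$.

By minimality, $u(t_1)\geq Q^{1-\gamma}u(t_0)\geq(1-\kappa)Qu(t_0)$. Hence
Lemma~\ref{lemrigid} applies, and
\begin{equation}
\label{start}
w(t_1)\leq u(t_1)/(2q^2).
\end{equation}
Minimality also shows that, whenever $q^jt_1\leq L$ with $j\in\N_0$,
\begin{equation}
\label{ugrows}
u(q^jt_1)\geq(q^jQ)^{1-\gamma}u(t_0)\geq\tfrac12q^{0.9j}u(t_1),
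\end{equation}
where we use $Q^{-\gamma}\geq\frac12$ and $u(t_1)\leq Qu(t_0)$.

We claim that $w(q^jt_1)\leq q^{0.68j}w(t_1)$ for these $j$. This is trivial for
$j=0$. If it holds for $j$, then (\ref{start}--\ref{ugrows}) give
$u(q^jt_1)\geq q^2w(q^jt_1)$, and Lemma~\ref{lemcontr} gives the claim for $j+1$.
Since $w$ is increasing and $w(t_1)\leq Ct_1$, we conclude that
$w(t)\leq Ct^{0.68}t_1^{0.32}\leq L^{0.001}t^{0.68}$ for $t_1\leq t\leq L$.
\end{proof}

\subsection{Second proposition}

\begin{prop}
\label{prop2}
If $L$ is large and $u(L)\geq L^{1-\delta_0}$, then the events
\begin{equation}
\{M^-(L)>L^{0.685}\}\quad\text{and}\quad\{M^+(L)<L^{0.69}\}
\end{equation}
are negligible.
\end{prop}

\begin{proof}
The first event is negligible by Lemma~\ref{lemu}(a), because
$w(L)\leq L^{0.681}$. For the second we build a staircase out of $m$ blocks, with
steps of width $r$ and duration $h$, where
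\begin{equation}
r=\lceil L^{0.495}\rceil,\qquad m=\lceil L^{0.195}\rceil,\qquad h=L^{0.72}.
\end{equation}

\medskip\noindent
{\bf 1.} Let $B=\{M^+(-2r,[0,h])<5r\}$. By Lemma~\ref{lemu}(c),
$u(h)\geq\frac12hL^{-\delta_0}$. Since $r\geq h^{0.675}$, Lemma~\ref{lemu}(b) gives
\begin{equation}
\label{PB}
P\{B\}\leq30\,rL^{\delta_0}/h\leq L^{-0.22}.
\end{equation}
For $0\leq j<m$ and $s\geq0$, let $F_j(s)$ be the indicator of $B$, evaluated after
the origin of the whole system has been moved to position $jr+\zeta(s)$ and time
$s$. By \eqref{frames},
\begin{equation}
\label{success}
F_j(s)=0\quad\Longrightarrow\quad M^+((j-1)r,[s,s+h])\geq3r.
\end{equation}
Let $\kF(s)$ be generated by $N(0)$ and all clocks up to time $s$, and let
$\phi(\eta)=P\{B\mid N(0)=\eta\}$. Then $F_j(s)$ is $\kF(s+h)$-measurable, and
\[
\phi_j(s):=E\{F_j(s)\mid\kF(s)\}=\phi\big(N(jr+\zeta(s)+\cdot,s)\big).
\]

\medskip\noindent
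{\bf 2.} We show that, outside a negligible event,
\begin{equation}
\label{phiav}
\int_0^L\sum_{j=0}^{m-1}\phi_j(s)\,ds\leq\tfrac1{10}L.
\end{equation}
Define $\psi$ in the same way as $\phi$, but with the modified arrows for $T=h$.
Since $h^{0.67}<r$, (R3) and Proposition~\ref{proploc} show that $\psi$ depends
only on $(\eta(x))_{|x|\leq4r}$, and that $\nu(|\phi-\psi|)$ is negligible. Apply
Lemma~\ref{lemav} with $\ell=\lceil L^{0.497}\rceil$. Then $\nu(G^c)$ is
negligible, and hence so is $\nu(|\phi-V|)$. By \eqref{PB},
\[
m\,\nu(\psi)^{0.9}\leq CL^{0.195-0.198}=o(1),\qquad\theta L\geq cL^{0.004}.
\]
So \eqref{expav} shows that the integral in \eqref{phiav}, with $V$ in place of
$\phi$, exceeds $\frac1{20}L$ with probability at most $\exp(-cL^{0.004})$. By
stationarity, replacing $V$ by $\phi$ changes the integral by an amount with
negligible mean. This proves \eqref{phiav}.

\medskip\noindent
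{\bf 3.} Let $n=\lfloor L/h\rfloor$. Since
$E\{e^{F_j(s)}\mid\kF(s)\}\leq e^{2\phi_j(s)}$, successive conditioning gives
\[
E\exp\sum_{i=0}^{n-1}\big[F_j(s+ih)-2\phi_j(s+ih)\big]\leq1,\qquad0\leq s<h.
\]
Averaging over $s$ and using Jensen's inequality, we get
\[
E\exp\Big[\frac1h\int_0^{nh}(F_j(s)-2\phi_j(s))\,ds\Big]\leq1.
\]
The last integral therefore exceeds $L/(10m)$ with probability at most
$\exp(-L/(10mh))\leq\exp(-cL^{0.085})$. Sum over $j$ and use \eqref{phiav}. Since
$\frac12L+mh\leq nh$, we find that, outside a negligible event,
\[
\int_0^{L/2}\sum_{j=0}^{m-1}F_j(s+jh)\,ds
\leq\sum_{j=0}^{m-1}\int_0^{nh}F_j(s)\,ds\leq\tfrac3{10}L.
\]
The integrand on the left takes values in $\N_0$. Hence there is an
$s_0\in[0,\frac12L]$ such that $F_j(s_0+jh)=0$ for all $0\leq j<m$.

\medskip\noindent
{\bf 4.} By \eqref{wbound}, $w(2h)\leq2L^{0.4906}$. Apply the mirror image of
Lemma~\ref{lemu}(a) to the intervals $[ih,(i+2)h]$. Outside a negligible event,
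\begin{equation}
\label{ratchet}
M^-(jr,J)<r\quad\text{for all }0\leq j\leq m+1
\text{ and all }J\subset[0,L]\text{ with }|J|=h.
\end{equation}
Let $Y$ be the path that starts from site $0$ at time $s_0$. We show by induction
that $Y(s_0+jh)\geq jr$ for $0\leq j\leq m$. Suppose that this holds for some
$j<m$, and let $J=[s_0+jh,s_0+(j+1)h]$. By \eqref{ratchet}, $Y$ stays above
$(j-1)r$ throughout $J$. By \eqref{success} and (R2), it is $\geq(j+2)r$ at some
time in $J$. By \eqref{ratchet} again, it stays above $(j+1)r$ for the rest of
$J$. This completes the induction, and shows that $M^+(L)\geq mr\geq L^{0.69}$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}
\label{S4}

\begin{proof}
Let $L$ be large, and put
\begin{equation}
H=L^{10},\qquad T=2L^{13},\qquad\lambda^\pm=E\{M^\pm(H)\}/H,\qquad
v_L=\chi+\lambda^+-\lambda^-.
\end{equation}
Note that $\lambda^\pm\leq C$ and $\sigma(T)\leq CL^{8.71}$. In Steps 1--3 we show
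that, for each $t\in[L^{11},L^{13}]$, outside a negligible event,
\begin{equation}
\label{onescale}
|\kG(t)/t-v_L|\leq CL^{-\delta_0}.
\end{equation}

\medskip\noindent
{\bf 1.} Consider a chain \eqref{chain} of $n\geq\frac12L$ intervals of length $H$
in $[0,T]$. By Lemma~\ref{lemchain} and (R4), outside a negligible event the $M_i$
coincide with independent variables that are bounded by $CH$ and have means
$\lambda^+H+O(1)$. By Hoeffding's inequality, outside a negligible event,
\begin{equation}
\label{hoeff}
\Big|\sum_{i=1}^nM_i-n\lambda^+H\Big|\leq nHL^{-1/4}.
\end{equation}
Take $n=\lceil t/H\rceil$ consecutive intervals, starting at time $0$. From
\eqref{subadd}, \eqref{hoeff} and their mirror images we get that, outside a
negligible event,
\begin{equation}
\label{upper}
-\lambda^--CL^{-1/4}\leq X(t)/t\leq\lambda^++CL^{-1/4}.
\end{equation}

\medskip\noindent
{\bf 2.} Suppose that $u(L)\geq L^{1-\delta_0}$, and let
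$D=\lceil L^{0.685}\rceil+2$. By Proposition~\ref{prop2} and (R4), outside a
negligible event we have $|X|\leq\frac12L^{14}$ on $[0,T]$, and
\[
M^-(x,J)\leq D,\qquad M^+(x,J)\geq4D
\]
for all $|x|\leq L^{14}$ and all $J=[iL,(i+1)L]$ that meet $[0,T]$. Within one such
$J$, the path $X$ cannot lose more than $D$. In particular, it stays
$\geq X(iL)-D$. By (R2) it is then $\geq X(iL)+3D$ at some time in $J$, and so
$X((i+1)L)\geq X(iL)+2D$. Consequently,
\begin{equation}
\label{advance}
X(s')-X(s)\geq2D\Big(\frac{s'-s}{L}-3\Big),\qquad0\leq s\leq s'\leq T.
\end{equation}

Let $H'=L^{9.75}$. By \eqref{advance}, $X$ gains at least $\sigma(T)$ over any
time interval of length at least $H'$. Consider the chain with $x_1=0$ and
\[
J_i=[\,i(H+H')-H,\;i(H+H')\,],\qquad1\leq i\leq n=\lfloor t/(H+H')\rfloor.
\]
We claim that $X\geq x_i$ throughout $J_i$. This holds for $i=1$. If it holds for
$i$, then by (R2) we have $X\geq x_i+M_i$ at some time in $J_i$. Every time in
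$J_{i+1}$ comes at least $H'$ later, so $X\geq x_{i+1}$ throughout $J_{i+1}$. The
claim follows. Together with (R2) and \eqref{advance}, it gives
$X(t)\geq\sum_{i=1}^nM_i-6D$. By \eqref{hoeff}, outside a negligible event,
\begin{equation}
\label{lower}
X(t)/t\geq\lambda^+-CL^{-1/4}.
\end{equation}

\medskip\noindent
{\bf 3.} By Lemma~\ref{lemu}(c), $\lambda^+\leq2u(L)/L$ and
$\lambda^-\leq2w(L)/L$. We distinguish three cases.
\begin{itemize}
\item[(i)] If $u(L)$ and $w(L)$ are both less than $L^{1-\delta_0}$, then
$\lambda^\pm\leq2L^{-\delta_0}$, and \eqref{onescale} follows from \eqref{upper}.
\item[(ii)] If $u(L)\geq L^{1-\delta_0}$, then $\lambda^-\leq2L^{-0.319}$ by
Proposition~\ref{prop1}, and \eqref{onescale} follows from \eqref{upper} and
\eqref{lower}.
\item[(iii)] The case $w(L)\geq L^{1-\delta_0}$ is the mirror image of (ii).
\end{itemize}

\medskip\noindent
{\bf 4.} If $L\leq L'\leq L^{1.1}$, then \eqref{onescale} applies with $t=L^{13}$
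for both $L$ and $L'$. Hence $|v_L-v_{L'}|\leq CL^{-\delta_0}$. Summing along the
scales $L^{1.1^j}$, $j\in\N_0$, we see that $v_L$ converges to a limit $v(\mu)$, and
that $|v_L-v(\mu)|\leq CL^{-\delta_0}$. Taking $L=t^{1/11}$ in \eqref{onescale}, we
conclude that, outside a negligible event,
\begin{equation}
\label{fixedt}
|\kG(t)-v(\mu)t|\leq Ct^{1-\delta_0/11}.
\end{equation}
Apply this at all integer times in $[t^{1/2},t]$. Outside a negligible event, the
green particle makes at most $3t^{1/2}$ jumps before time $t^{1/2}+1$, and at most
$3t^{1/2}$ jumps in each unit time interval up to time $t$. This proves (a) for
every sufficiently small absolute $\delta>0$.

\medskip\noindent
{\bf 5.} Let $\mu<\mu'$ be in $\kK$. Since $\nu_\mu$ is stochastically smaller than
$\nu_{\mu'}$ and the red dynamics is attractive, we can couple the two stationary
red fields so that $N\leq N'$. At any given space-time point they then differ with
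probability at most $\mu'-\mu$. Build $\kG$ and $\kG'$ from the same clocks. The
expected number of rings in $[-3t,3t]\times[0,t]$ that produce different arrows is
at most $Ct^2(\mu'-\mu)$. If there is no such ring, and $\kG$ makes at most $3t$
jumps, then $\kG(t)=\kG'(t)$. Using \eqref{fixedt} at both densities, we find that,
for large $t$,
\[
|v(\mu)-v(\mu')|\leq Ct^{-\delta_0/11}\qquad
\text{whenever }t^2(\mu'-\mu)\leq c.
\]
The choice $t=(\mu'-\mu)^{-1/3}$ gives (b) with exponent $\delta_0/33$ when
$\mu'-\mu$ is small. Since $|v|\leq1$, this is enough.
\end{proof}

\appendix

\section{Lateral independence}
\label{appA}

We prove Proposition~\ref{proploc}. The idea is that changing one input creates a
few second class particles, and that these stay close to a characteristic.

\medskip\noindent
{\bf 1.} We use the standard construction of $N$ (see \cite{An} and
\cite[Chapter VIII]{Li}). To each $x\in\Z$ and each sign attach a Poisson process
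on $[0,\infty)^2$ with intensity $a^\pm\,dt\,dy$. At a point $(t,y)$ of this
process, a particle moves from $x$ to $x\pm1$ if $y<b(N(x,t-),N(x\pm1,t-))$. Two
configurations that differ by one particle at the origin, and are run with the
same clocks, differ by exactly one particle at all times. Its position $\xi(t)$ is
the \emph{second class particle}. It makes steps of size 1 at a bounded rate. We
claim that
\begin{equation}
\label{SC}
P\Big\{\sup_{0\leq t\leq T}|\xi(t)-\chi t|\geq y\Big\}\leq C\exp(-y^{0.01}),
\qquad T\geq1,\ y\geq\tfrac12T^{0.67}.
\end{equation}

In cases (I) and (Z), and in case (E) with $a^+=a^-$, the process $\xi(t)-\chi t$ is
a martingale. The exponential martingale inequality bounds the left side of
\eqref{SC} by $2\exp[-cy^2/(T+y)]$. So in these cases \eqref{SC} holds regardless of
the initial configuration.

In case (E) with $a^+\neq a^-$, let the occupation numbers away from the origin
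have law $\nu_\mu$. By \cite[Theorem 2.5]{LS}, with constants that are uniform for
$\mu$ in compact subsets of $(0,1)$,
\begin{equation}
\label{LSbound}
P\{|\xi(t)-\chi t|>z\,t^{2/3}\}\leq Ce^{-cz^3},\qquad t\geq C,\ 1\leq z\leq ct^{1/3}.
\end{equation}
Let $y$ be large, and let $t\leq T$ be an integer. If $t\leq cy$, then
$P\{|\xi(t)-\chi t|>\frac12y\}\leq e^{-cy}$, because the jump rate is bounded.
Otherwise use \eqref{LSbound} with
$z=\min\{\frac12yt^{-2/3},ct^{1/3}\}\geq cy^{0.0049}$. Summing over $t$, and
bounding the number of jumps between consecutive integer times, we obtain
\eqref{SC}. With a larger $C$, it remains valid when we condition on the
occupation number at one more point.

\medskip\noindent
{\bf 2.} Let $\Phi$ be the restriction of $N$ to the sites $-R,\dots,R$ and the
times $[0,T]$. Fix a site $x$ with $|x|\geq T^{0.67}$, and put
$\varepsilon_x=\exp(-(|x|/2)^{0.01})$. A second class particle created at site $x$
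or next to it can reach $[-R,R]$ only by deviating from its characteristic by at
least $\frac12|x|$. By \eqref{SC}, it does so before time $T$ with probability at
most $C\varepsilon_x$.

Resampling $N(x,0)$ amounts to adding or removing particles one at a time, and
their expected number is at most $2\mu$. So it changes $\Phi$ with probability at
most $C\varepsilon_x$.

Next, add one point $(s,y)$ to a red clock at site $x$. Let $\eta$ be the
configuration just before time $s$, which has law $\nu$. Nothing happens unless $y$
is less than the relevant value of $b$, and this value has bounded mean. If a
particle does move, then the configurations with and without the move both arise
from a common configuration by adding one particle. So $\Phi$ changes only if one
of two second class particles reaches $[-R,R]$. The clocks after time $s$ are
independent of $\eta$. Hence
\begin{equation}
\label{influence}
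\int_0^Tds\int_0^\infty dy\;P\{\text{adding }(s,y)\text{ changes }\Phi\}
\leq CT\varepsilon_x.
\end{equation}

\medskip\noindent
{\bf 3.} Let $\Phi'$ be obtained from $\Phi$ by replacing the inputs at all sites
$|x|\geq T^{0.67}$ by an independent copy. Let $\Phi^{(n)}$ be obtained by doing
this only for $|x|\leq n$ and, in the red clocks, only for the points with
$s\leq T$ and $y\leq n$.

We pass from $\Phi$ to $\Phi^{(n)}$ one change at a time. Give an independent
uniform label in $[0,1]$ to each old clock point that is to be removed, to each
new clock point, and to each occupation number that is to be resampled. Carry out
these finitely many changes in the order of their labels. For every
$\vartheta\in[0,1]$, the system in which the changes with labels below $\vartheta$
have been made has the original law. By Step 2 and the Mecke formula for Poisson
processes, the expected number of changes that affect $\Phi$ is at most
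$CT\sum_{|x|\geq T^{0.67}}\varepsilon_x$. So $P\{\Phi\neq\Phi^{(n)}\}$ is
negligible, uniformly in $n$.

To let $n\to\infty$, identify the range of $\Phi$ with a Borel subset of $[0,1]$,
and approximate $\Phi$ in $L^1$ by functions of the inputs with bounded $|x|$ and
$y$. This shows that $\Phi^{(n)}\to\Phi'$ in probability. Hence
$P\{\Phi\neq\Phi'\}\leq\liminf_nP\{\Phi\neq\Phi^{(n)}\}$ is negligible.

\medskip\noindent
{\bf 4.} The arrows at site $0$ are a function of $\Phi$ and of the green clock at
site $0$. Define the modified arrows at site $0$ by using $\Phi'$ instead of
$\Phi$. Do the same around every site $x$, each time with a fresh independent copy
of the inputs, which serves as the auxiliary variable attached to $x$. The
resulting field has all the properties stated in Proposition~\ref{proploc}. \qed

\end{document}
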